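\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\ecd}{\operatorname{ecd}}
\newcommand{\KG}{\operatorname{KG}}
\newcommand{\dom}{\operatorname{dom}}

\begin{document}

\title{Ramsey theorems for Kneser-type hypergraphs\\ and Euclidean simplices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fix integers $r>t\ge 1$ and $c\ge 1$, and a real $\varepsilon>0$. Suppose that $\cal P$ is a partition of $[n]$ into parts of size at most $r$ and that the family $\cal F$ has equitable $r$-colorability defect at least $\varepsilon n$. We show that for large $n$, every $c$-coloring of the $t$-tuples of disjoint $\cal P$-admissible members of $\cal F$ is homogeneous on some $r$ disjoint admissible members. The case $t=1$ follows from a theorem of Azarpendar and Jafari. The case $t=2$ determines the Ramsey numbers of Kneser graphs asymptotically: every $c$-coloring of the edges of $\KG((r+o(1))k,k)$ has a monochromatic $K_r$. The proof gives a Ramsey theorem for probability distributions on admissible sets. From it we deduce that the finite ordered affinely independent Euclidean metric spaces form a Ramsey class, which answers a question of Nguyen Van Th\'e.
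\end{abstract}

\section{Introduction}

Fix integers $n\ge1$ and $r\ge2$, a family $\cal F$ of non-empty subsets of $[n]=\{1,\dots,n\}$, and a partition $\cal P$ of $[n]$ whose parts have at most $r$ elements. A set is \emph{$\cal P$-admissible} if it meets each part at most once. The Kneser-type hypergraph $\KG^r({\cal F},{\cal P})$ has the admissible members of $\cal F$ as vertices, and $r$ of them form an edge if they are pairwise disjoint. Following Abyazi Sani and Alishahi \cite{AA}, let $\ecd^r({\cal F})$ be the least number of points that must be left uncovered by $r$ disjoint subsets of $[n]$ whose sizes differ by at most one and none of which contains a member of $\cal F$. The following extension of the theorem of Alon, Frankl and Lov\'asz \cite{AFL} is due to Azarpendar and Jafari \cite{AJ}.

\begin{theorem}\label{AJ}
If $\ecd^r({\cal F})>c(r-1)$, then every $c$-coloring of the vertices of $\KG^r({\cal F},{\cal P})$ has a monochromatic edge.
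\end{theorem}

Much less is known when pairs of sets are colored. Let $\KG(n,k)$ be the Kneser graph, and let $n_c(r,k)$ be the least $n$ such that every $c$-coloring of its edges has a monochromatic $K_r$. These numbers were studied, for two colors, by Heath, McCourt, Parker, Schwieder and Zerbib \cite{HMPSZ}, who were motivated by questions of Holmsen, Hru\v{s}\'ak and Rold\'an-Pensado and of P\'alv\"olgyi. Clearly $n_c(r,k)/k$ lies between $r$ and the $c$-color Ramsey number of $K_r$. To our knowledge, its limit as $k\to\infty$ was not known even for triangles and two colors.

The closest earlier result is P\'alv\"olgyi's Kneser-shift theorem \cite{P}. It says that if $r$ is prime and $n-rk$ is large in terms of $r$ and $c$, then for every $c$-coloring of the $(r-1)$-tuples of disjoint $k$-subsets of $[n]$ there are disjoint $F_1,\dots,F_r$ such that $(F_1,\dots,F_{r-1})$ and $(F_2,\dots,F_r)$ have the same color. Our first result makes all increasing subtuples alike, for every $r$, under a stronger hypothesis on the defect.

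\begin{theorem}\label{kneser}
For all integers $r>t\ge1$, $c\ge1$ and every $\varepsilon>0$ there is $n_0$ with the following property. Let $n\ge n_0$, let the parts of $\cal P$ have size at most $r$, and let $\ecd^r({\cal F})\ge\varepsilon n$. Color the ordered $t$-tuples of pairwise disjoint $\cal P$-admissible members of $\cal F$ with $c$ colors. Then there are pairwise disjoint $\cal P$-admissible $F_1,\dots,F_r\in{\cal F}$ such that all tuples $(F_{i_1},\dots,F_{i_t})$ with $i_1<\dots<i_t$ have the same color.
\end{theorem}

In particular $n_c(r,k)=(r+o(1))k$ for all fixed $r$ and $c$; see Section \ref{examples}.

The same method settles a problem in structural Ramsey theory. For finite ordered structures we write $C\to(B)^A_c$ if every $c$-coloring of the copies of $A$ in $C$ is constant on the copies of $A$ inside some copy of $B$. An \emph{ordered simplex} is a finite affinely independent subset of a Euclidean space, together with a linear order. Its copies are its images under order-preserving isometries. Ne\v{s}et\v{r}il \cite{N} proved that finite ordered metric spaces form a Ramsey class, and Nguyen Van Th\'e \cite{NVT} asked whether ordered simplices do. When $A$ is a point, this is the subject of the theorem of Frankl and R\"odl \cite{FR2} that simplices are Ramsey in Euclidean space. Matou\v{s}ek and R\"odl \cite{MR} strengthened their theorem to spheres of almost optimal radius. We prove the statement for every $A$.

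\begin{theorem}\label{euclid}
For all ordered simplices $A,B$ and every $c\ge1$ there is an ordered simplex $C$ with $C\to(B)^A_c$. It can be chosen on a sphere of any prescribed radius larger than the circumradius of $B$.
\end{theorem}

Both theorems follow from one statement about admissible sets. Fix $q\ge1$ and put $\Sigma=\{0,1,\dots,q\}$. An admissible subset of a part of size $q$ is a letter of $\Sigma$, where $0$ stands for the empty set. For a graph $G$ on $V$, let
$$\Omega(G)=\{x\in\Sigma^V:\ \text{there is no edge $uv$ of $G$ with }x_u=x_v\ne0\}.$$
These are the ways to give each vertex an admissible subset of one part so that adjacent vertices get disjoint sets.

\begin{definition}
A \emph{model} consists of a finite linearly ordered set $V$, a graph $G$ on $V$, and a probability distribution $\nu$ with rational values whose support is exactly $\Omega(G)$. Every $K\subseteq V$ is a model with the induced order, the induced graph $G[K]$ and the marginal $\nu|_K$. Isomorphisms preserve the order, the graph and the distribution.
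\end{definition}

\begin{theorem}\label{main}
For all models $A,B$ and every $c\ge1$ there is a model $C$ with $C\to(B)^A_c$.
\end{theorem}

\begin{remark}
The setting of admissible sets is taken from \cite{AJ}. There, large disjoint admissible sets are cut down to an equitable family, which must contain a member of $\cal F$. We use that step in Section \ref{secAJ}. We do not use the $\mathbb Z_p$-Tucker lemma of \cite{AJ}. Its place is taken by the intersection theorem of Frankl and R\"odl \cite{FR1}.

The amalgamation scheme is the partite construction of Ne\v{s}et\v{r}il and R\"odl \cite{NR2}, and Lemma \ref{sparse} is a standard use of it (compare \cite{HN}). Changing one variable at a time is reminiscent of H\k{a}z\l a, Holenstein and Mossel \cite{HHM}, and the M\"obius inversion is that of the Hammersley--Clifford theorem. The main new step is Proposition \ref{partite}.
\end{remark}

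\section{Reduction of Theorem \ref{main}}

In this section we reduce Theorem \ref{main} to a statement about $t$-partite graphs. All graphs are finite, and the empty set counts as a clique.

For a rational distribution $\mu$ on $\Sigma^V$, let $T_n(\mu)$ be the set of families $x=(x_v)_{v\in V}$ of words $x_v\in\Sigma^n$ in which each $\sigma\in\Sigma^V$ occurs exactly $n\mu(\sigma)$ times as a column. We use this notation for other finite alphabets too.

\begin{proposition}\label{partite}
Let $\Lambda$ be a graph on $U$ and let $\pi:U\to[t]$ be a proper coloring of $\Lambda$. Let $H$ be a graph on $[t]$, and let $G$ consist of the edges of $\Lambda$ that $\pi$ maps to edges of $H$. Let $\alpha$ and $\nu$ be rational distributions with supports $\Omega(H)$ and $\Omega(G)$. Suppose that
\begin{equation}\label{cliques}
\nu|_K=\alpha|_{\pi(K)}\qquad\text{for every clique $K$ of $\Lambda$},
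\end{equation}
where $K$ is identified with $\pi(K)$. If $n=j!$ and $j$ is large enough in terms of these data and $c$, then for every $c$-coloring of $T_n(\alpha)$ there is $x\in T_n(\nu)$ whose restrictions to the $t$-cliques of $\Lambda$ all have the same color.
\end{proposition}

We prove this in Section \ref{secproof}. The reduction needs some notation and two lemmas.

For $x\in\Omega(G)$ put $\dom x=\{v:x_v\ne0\}$. Write $\sigma\le x$ if $\sigma$ arises from $x$ by changing some letters to $0$; then $\sigma\in\Omega(G)$. For a signed measure $\mu$ on $\Omega(G)$ and $\sigma\in\Omega(G)$ define
$$m_\sigma(\mu)=\sum_{x\ge\sigma}\mu(x),\qquad \delta_\sigma=\sum_{\tau\le\sigma}(-1)^{|\dom\sigma|-|\dom\tau|}\,{\bf 1}_\tau ,$$
where ${\bf 1}_\tau$ is the unit mass at $\tau$. Then $m_\tau(\delta_\sigma)$ is $1$ for $\tau=\sigma$ and $0$ otherwise. Hence
\begin{equation}\label{mobius}
\mu=\sum_{\sigma}m_\sigma(\mu)\,\delta_\sigma .
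\end{equation}
Applied to $G[K]$, this shows that $\mu|_K=0$ if and only if $m_\sigma(\mu)=0$ for all $\sigma$ with $\dom\sigma\subseteq K$. In particular $\delta_\sigma|_K=0$ when $\dom\sigma\not\subseteq K$.

For $\lambda>0$ put $\mu^\lambda=\sum_\sigma\lambda^{|\dom\sigma|}m_\sigma(\mu)\delta_\sigma$. This operation commutes with taking marginals, and $(\mu^\lambda)^\theta=\mu^{\lambda\theta}$. If $\mu$ is a distribution and $0<\theta<1$, then $\mu^\theta$ is obtained by sampling from $\mu$ and changing each letter to $0$ independently with probability $1-\theta$.

\begin{lemma}\label{fill}
Let $G$ be a spanning subgraph of $\Lambda$ and let $\theta\in(0,1)$ be rational. Let $\mu$ be a rational distribution on $\Omega(G)$ such that $\mu|_K$ has support $\Omega(G[K])$ for every clique $K$ of $\Lambda$. Then there is a rational distribution $\nu$ with support $\Omega(G)$ such that $\nu|_K=(\mu|_K)^\theta$ for every clique $K$ of $\Lambda$.
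\end{lemma}

\begin{proof}
Call $x\in\Omega(G)$ \emph{small} if $\dom x$ is a clique of $\Lambda$. A small $x$ lies below some element of the support of $\mu$, so $\mu^\theta(x)>0$. Let $u$ be the counting measure on $\Omega(G)$ and put
$$\xi=u-\sum_{\sigma\text{ small}}m_\sigma(u)\,\delta_\sigma .$$
The marginal of $\xi$ on every clique is zero, and so is its total mass. Also $\xi(x)=1$ for every $x$ that is not small. Thus $\nu=\mu^\theta+\eta\xi$ works for a sufficiently small rational $\eta>0$.
\end{proof}

Let $E$ be a non-empty family of $t$-cliques of a graph $\Lambda$. A family $\Phi$ of maps from $V(\Lambda)$ to a set $X$, each injective on cliques, is \emph{Ramsey for $E$} if for every $c$-coloring of the $t$-subsets of $X$ there is $\varphi\in\Phi$ such that all $\varphi(e)$, $e\in E$, have the same color. An \emph{embedding} of graphs will mean an injective homomorphism.

\begin{lemma}\label{sparse}
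Suppose that $X$ is finite and $\Phi$ is Ramsey for $E$. Then there are a graph $\Lambda'$, a map $\rho:V(\Lambda')\to X$ and a family $\Psi$ of embeddings $\Lambda\to\Lambda'$ such that
\begin{enumerate}
\item $\Psi$ is Ramsey for $E$, and $\rho\psi\in\Phi$ for all $\psi\in\Psi$;
\item $\rho$ maps each clique of $\Lambda'$ injectively onto a set $\varphi(K)$, where $\varphi\in\Phi$ and $K$ is a clique of $\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Gamma_0$ be a disjoint union of copies of $\Lambda$, one for each $\varphi\in\Phi$, and let $\rho=\varphi$ on that copy. It has property 2. We treat the sets $\varphi(e)$, with $\varphi\in\Phi$ and $e\in E$, one at a time.

Suppose that $(\Gamma,\rho)$ has property 2 and contains a copy of $(\Gamma_0,\rho)$, and let $s=\{s_1,\dots,s_t\}$ be the next set. Let $Q\neq\emptyset$ be the set of cliques of $\Gamma$ that map onto $s$. For $K\in Q$ let $K(i)$ be its vertex over $s_i$. By the Hales--Jewett theorem \cite{HJ}, choose $L$ such that every $c$-coloring of $Q^L$ has a monochromatic combinatorial line. Put $W_i=\rho^{-1}(s_i)^L$.

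A line $\ell$ is given by a non-empty set $J\subseteq[L]$ and by elements $K_j\in Q$ for $j\notin J$. Define a map $g_\ell$ on $V(\Gamma)$ as follows. If $\rho(u)=s_i$, then $g_\ell(u)\in W_i$ has $j$th coordinate $u$ for $j\in J$ and $K_j(i)$ for $j\notin J$. If $\rho(u)\notin s$, then $g_\ell(u)$ is a new vertex $(u,\ell)$. Let $\Gamma^+$ be the union of the graphs $g_\ell(\Gamma)$, with $\rho(g_\ell(u))=\rho(u)$. Each $g_\ell$ is an embedding.

Each $g_\ell(\Gamma)$ is an induced subgraph of $\Gamma^+$. Indeed, all edges at $(u,\ell)$ come from $g_\ell$. An edge inside $\bigcup W_i$ joins two different sets $W_i$ and is an edge of $\Gamma$ in every coordinate. If its ends are $g_\ell(u)$ and $g_\ell(v)$, a coordinate in $J$ shows that $uv$ is an edge.

Hence a clique of $\Gamma^+$ containing some $(u,\ell)$ is the image under $g_\ell$ of a clique of $\Gamma$. Any other clique maps injectively into $s$. So $\Gamma^+$ has property 2. Moreover, $(K_1,\dots,K_L)\in Q^L$ determines the clique $\{(K_1(i),\dots,K_L(i)):i\in[t]\}$. By the choice of $L$, for every $c$-coloring of the $t$-subsets of $V(\Gamma^+)$ there is $\ell$ such that all $g_\ell(K)$, $K\in Q$, have the same color.

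Let $\Lambda'$ be the last graph constructed, and let $\Psi$ consist of all embeddings $\psi:\Lambda\to\Lambda'$ with $\rho\psi\in\Phi$. Given a coloring, go backwards through the steps. This gives a $\rho$-preserving embedding of $\Gamma_0$ in which, for each treated set $s$, the color of a clique over $s$ depends only on $s$. Give $s$ this color, and color the other $t$-subsets of $X$ arbitrarily. Choose $\varphi\in\Phi$ for this coloring. The corresponding copy of $\Lambda$ in $\Gamma_0$ gives the required $\psi$.
\end{proof}

\begin{lemma}\label{reduction}
Proposition \ref{partite} implies Theorem \ref{main}.
\end{lemma}

\begin{proof}
We may assume that $A$ has $t\ge1$ vertices and that $B$ contains a copy of $A$. Regard $A$ and $B$ as ordered relational structures, with one relation for each isomorphism type of non-empty submodel of $B$. An increasing tuple satisfies exactly the relation of its own type. Finite ordered relational structures form a Ramsey class with respect to induced copies \cite{NR1,AH}. So there is such a structure $D$ with $D\to(B)^A_c$.

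Call a subset of a copy of $B$ in $D$ a \emph{face}. Since copies are induced, a face $K$ inherits the same model structure from every copy that contains it. Write $\nu_K$ for its distribution. Let $d_1,\dots,d_M$ be the faces isomorphic to $A$. By continuity, choose a rational $\theta\in(0,1)$ such that $\nu_B^\lambda$ is positive on all of $\Omega(G_B)$ for $1\le\lambda\le\theta^{-M}$, where $G_B$ and $\nu_B$ are the graph and the distribution of $B$.

A \emph{picture of level $\lambda$} is a triple $(\Lambda,\pi,\nu)$ with the following properties.
\begin{enumerate}
\item $\Lambda$ is a graph, and $\pi:V(\Lambda)\to V(D)$ maps each clique injectively onto a face.
\item $\nu$ is a rational distribution with support $\Omega(G)$. Here $G$ consists of the edges $uv$ of $\Lambda$ such that $\pi(u)$ and $\pi(v)$ are adjacent in the model $\{\pi(u),\pi(v)\}$.
\item $\nu|_K=\nu_{\pi(K)}^\lambda$ for every clique $K$ of $\Lambda$.
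\end{enumerate}
Let $\Lambda_0$ be a disjoint union of complete graphs, one over each copy of $B$ in $D$. With the product of the distributions $\nu_B^{\theta^{-M}}$ it is a picture of level $\theta^{-M}$.

Suppose that $1\le i\le M$ and that $(\Lambda,\pi,\nu)$ is a picture of level $\lambda=\theta^{i-1-M}$ into which $\Lambda_0$ embeds compatibly with $\pi$. Let $E$ be the set of cliques over $d_i$. Apply Proposition \ref{partite} to the subgraph induced on $U=\pi^{-1}(d_i)$, with the distributions $\nu|_U$ and $\alpha=\nu_{d_i}^\lambda$. Take $n$ so large that $n\nu$ is integral. Then every element of $T_n(\nu|_U)$ extends to an element of $T_n(\nu)$. Consequently the maps
$$\varphi_x:V(\Lambda)\to X=V(D)\times\Sigma^n,\qquad \varphi_x(v)=(\pi(v),x_v),\qquad x\in T_n(\nu),$$
form a family that is Ramsey for $E$.

Take $\Lambda'$, $\rho$ and $\Psi$ from Lemma \ref{sparse}. The first component of $\rho$ is a map $\pi':V(\Lambda')\to V(D)$, with $\pi'\psi=\pi$ for all $\psi\in\Psi$. The second component gives each vertex a word. Let $\mu$ be the distribution of a uniformly random column of this family of words. By property 2 of Lemma \ref{sparse}, $\pi'$ maps each clique $K$ injectively onto a face, and $\mu|_K=\nu_{\pi'(K)}^\lambda$. In particular $\mu$ is supported in $\Omega(G')$, where $G'$ is defined from $\Lambda'$ and $\pi'$ as above. Lemma \ref{fill} now gives $\nu'$ such that $(\Lambda',\pi',\nu')$ is a picture of level $\theta\lambda$.

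After $M$ steps we have a picture $(\Lambda,\pi,\nu)$ of level $1$. Order its vertices so that $\pi$ is weakly increasing, and let $C$ be the model with graph $G$ and distribution $\nu$. Each clique $K$ of $\Lambda$ is a submodel isomorphic to $\pi(K)$.

Color the copies of $A$ in $C$. Going backwards through the families $\Psi$, we find a $\pi$-preserving embedding of $\Lambda_0$ in which the color of a clique over $d_i$ depends only on $i$. Give $d_i$ this color, and color any other copy of $A$ in $D$ arbitrarily. Some copy of $B$ in $D$ is monochromatic, and the clique of $\Lambda_0$ over it gives a monochromatic copy of $B$ in $C$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{secproof}

It remains to prove Proposition \ref{partite}. If $\nu$ is replaced by the distribution that gives the same letter to all vertices with the same value of $\pi$, the conclusion is trivial. We will pass from this distribution to $\nu$ by changing one vertex at a time.

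We use the counting form of the Frankl--R\"odl theorem on intersection patterns of partitions \cite[Theorem 1.15]{FR1}. In our notation it reads as follows.

\begin{theorem}[Frankl--R\"odl]\label{FR}
Let $\mu$ be a rational distribution on a finite product $Z\times S$, positive at every point, with marginals $\mu_Z$ and $\mu_S$. For every $\gamma>0$ there is $\eta>0$ such that the following holds for all large $n$ with $n\mu$ integral. If ${\cal Z}\subseteq T_n(\mu_Z)$ and ${\cal S}\subseteq T_n(\mu_S)$ have density at least $e^{-\eta n}$, then a proportion at least $e^{-\gamma n}$ of the pairs in $T_n(\mu)$ lie in ${\cal Z}\times{\cal S}$.
\end{theorem}

We need a conditional version. Call a rational distribution $\mu$ on $Y\times Z\times S$ \emph{free over $Y$} if $\mu(y,z,s)>0$ whenever $\mu_{YZ}(y,z)>0$ and $\mu_{YS}(y,s)>0$.

\begin{lemma}\label{cond}
Let $\mu$ be free over $Y$. For every $\gamma>0$ there is $\eta>0$ such that the following holds for all large $n$ with $n\mu$ integral and all $y\in T_n(\mu_Y)$. Let $(z,s)$ be uniformly random subject to $(y,z,s)\in T_n(\mu)$. If $\Pr(z\in{\cal Z})$ and $\Pr(s\in{\cal S})$ are at least $e^{-\eta n}$, then $\Pr(z\in{\cal Z},\,s\in{\cal S})\ge e^{-\gamma n}$.
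\end{lemma}

\begin{proof}
Split $[n]$ into blocks according to the letters of $y$. Each block is a fixed positive proportion of $[n]$, and the restrictions of $(z,s)$ to the blocks are independent. By freeness, Theorem \ref{FR} applies on each block once the letters that do not occur there are discarded. So it is enough to show that the conclusion passes from two independent pairs $(z_1,s_1)$, $(z_2,s_2)$ to the pair $((z_1,z_2),(s_1,s_2))$.

Let $\eta_1,\eta_2$ work for the two pairs with $\gamma/2$, and let $\eta<\min(\eta_1,\eta_2)$. Let ${\cal Z}_1$ be the set of $z_1$ whose fiber in $\cal Z$ has probability at least $e^{-\eta n}/2$, and define ${\cal S}_1$ in the same way. Both sets have probability at least $e^{-\eta n}/2$. For large $n$ it follows that $(z_1,s_1)\in{\cal Z}_1\times{\cal S}_1$ with probability at least $e^{-\gamma n/2}$. Given any such pair, $(z_2,s_2)$ lies in the product of the two fibers with probability at least $e^{-\gamma n/2}$.
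\end{proof}

Now take the data of Proposition \ref{partite}. We may assume that $\Lambda$ has a $t$-clique, so that $\pi$ is onto. Suppose that the conclusion fails for infinitely many $n=j!$. From now on $n$ runs through these values. Fix a bad coloring for each of them, and let ${\cal R}_n\subseteq T_n(\alpha)$ be a largest color class.

Let $\cal M$ be the set of rational distributions $\mu$ on $\Sigma^U$ with $\mu|_K=\alpha|_{\pi(K)}$ for all cliques $K$ of $\Lambda$. They are all supported in $\Omega(G)$. Call $\mu\in{\cal M}$ \emph{good} if a uniformly random $x\in T_n(\mu)$ satisfies
\begin{equation}\label{event}
x|_e\in{\cal R}_n\quad\text{for every $t$-clique $e$ of $\Lambda$}
\end{equation}
with probability $e^{-o(n)}$. We will reach a contradiction by showing that $\nu$ is good.

Let $\mu_0$ be the law of $(y_{\pi(u)})_{u\in U}$, where $y$ has law $\alpha$. Then $\mu_0\in{\cal M}$. It is good, since for $\mu_0$ the event (\ref{event}) has probability at least $1/c$.

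For $w\in U$, let $N(w)$ be its neighborhood in $\Lambda$ and put $N[w]=N(w)\cup\{w\}$. We say that a distribution on $\Sigma^U$ is \emph{free at $w$} if it is free over $Y=\Sigma^{N(w)}$, with $Z=\Sigma^{U\setminus N[w]}$ and $S=\Sigma^{\{w\}}$.

\begin{lemma}\label{move}
Let $\mu$ be good. Let $\mu'$ be a rational distribution that is free at $w$ and has the same marginals as $\mu$ on $U\setminus\{w\}$ and on $N[w]$. Then $\mu'$ is good.
\end{lemma}

\begin{proof}
Every clique lies in $U\setminus\{w\}$ or in $N[w]$, so $\mu'\in{\cal M}$. Write $x=(y,z,s)$, where $y$, $z$ and $s$ are the restrictions to $N(w)$, $U\setminus N[w]$ and $w$. The conditions in (\ref{event}) with $w\notin e$ say that $z$ lies in a set ${\cal Z}_y$. Those with $w\in e$ say that $s$ lies in a set ${\cal S}_y$. By symmetry under permutations of $[n]$, the pair $(y,z)$ is uniform on $T_n(\mu|_{U\setminus\{w\}})$ and the pair $(y,s)$ is uniform on $T_n(\mu|_{N[w]})$. This holds whether $x$ is drawn from $T_n(\mu)$ or from $T_n(\mu')$.

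Let $p_n=e^{-o(n)}$ be the probability of (\ref{event}) for $\mu$. Then
$$\mathbb E_y\min\{\Pr(z\in{\cal Z}_y\mid y),\ \Pr(s\in{\cal S}_y\mid y)\}\ge p_n .$$
So with probability at least $p_n/2$ over $y$, both conditional probabilities are at least $p_n/2$. Fix $\gamma>0$ and apply Lemma \ref{cond} to $\mu'$ for each such $y$. For large $n$, the probability of (\ref{event}) for $\mu'$ is at least $e^{-\gamma n}p_n/2$. As $\gamma$ is arbitrary, $\mu'$ is good.
\end{proof}

\begin{lemma}\label{full}
Some good distribution has support $\Omega(G)$.
\end{lemma}

\begin{proof}
Among the good distributions whose support contains that of $\mu_0$, choose $\mu$ with the largest support $\Omega^*$. For $w\in U$, sample from $\mu$ and then resample the letter at $w$ from its conditional law given the letters on $N(w)$. The resulting distribution satisfies the hypotheses of Lemma \ref{move}, and its support contains $\Omega^*$. By maximality its support equals $\Omega^*$. This gives the following exchange property:
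\begin{quote}
$(*)$ If $x,x'\in\Omega^*$ agree on $N(w)$, then replacing $x_w$ by $x'_w$ in $x$ gives an element of $\Omega^*$.
\end{quote}

For $y\in\Omega(H)$ and $W\subseteq U$, let $y^W$ have the letter $0$ on $W$ and the letter $y_{\pi(u)}$ at each $u\notin W$. We show by induction on $|W|$ that $y^W\in\Omega^*$ for all $y$. For $W=\emptyset$ these elements form the support of $\mu_0$. Let $w\notin W$, and obtain $\bar y\in\Omega(H)$ from $y$ by changing $y_{\pi(w)}$ to $0$. As $\pi$ is a proper coloring, $y^W$ and $\bar y^W$ agree on $N(w)$. By $(*)$ we get $y^{W\cup\{w\}}\in\Omega^*$.

Now let $x\in\Omega(G)$. We show that $x\in\Omega^*$ by induction on $|\dom x|$. There are two cases.

\textbf{Case 1:} $K=\dom x$ is a clique of $\Lambda$. Put $y_{\pi(u)}=x_u$ for $u\in K$, and let $y$ be $0$ elsewhere. Then $y\in\Omega(H)$ by the definition of $G$, and $x=y^{U\setminus K}\in\Omega^*$.

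\textbf{Case 2:} $\dom x$ contains distinct vertices $u,w$ that are not adjacent in $\Lambda$. Changing $x_w$ to $0$ gives one element of $\Omega^*$, and changing $x_u$ to $0$ gives another. They agree on $N(w)$, so $(*)$ gives $x\in\Omega^*$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{partite}]
Let $\mu$ be as in Lemma \ref{full}. By (\ref{cliques}), $\mu$ and $\nu$ have the same marginals on cliques. So (\ref{mobius}) gives
$$\nu-\mu=a_1\delta_{\sigma_1}+\dots+a_l\delta_{\sigma_l},$$
where the $a_i$ are rational and no $\dom\sigma_i$ is a clique of $\Lambda$. For a large integer $L$, go from $\mu$ to $\nu$ by adding $a_1\delta_{\sigma_1}/L,\dots,a_l\delta_{\sigma_l}/L$ in turn, and repeating this $L$ times. Each intermediate measure has total mass $1$ and lies within $O(1/L)$ of the segment from $\mu$ to $\nu$. Hence, for large $L$, it is a distribution with support $\Omega(G)$. Such a distribution is free at every vertex $w$, because all neighbors of $w$ in $G$ lie in $N(w)$.

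Consider a step that adds a multiple of $\delta_{\sigma_i}$. Choose distinct $u,w\in\dom\sigma_i$ that are not adjacent in $\Lambda$. Then $\dom\sigma_i$ lies neither in $U\setminus\{w\}$ nor in $N[w]$, so the step preserves both marginals. By Lemma \ref{move}, it preserves goodness. Hence $\nu$ is good, and for large $n$ some $x\in T_n(\nu)$ satisfies (\ref{event}). This contradicts the choice of the colorings.
\end{proof}

By Lemma \ref{reduction}, Theorem \ref{main} follows. When we apply it, we always delete the vertices of $C$ that lie in no copy of $B$. This preserves $C\to(B)^A_c$.

\section{A Ramsey version of a theorem of Azarpendar and Jafari}\label{secAJ}

We now spread the distribution of Theorem \ref{main} over the parts of $\cal P$, and then use the equitable defect as in \cite{AJ}.

\begin{proof}[Proof of Theorem \ref{kneser}]
We may assume that $\varepsilon\le1$. Take $q=r$ and a rational $\eta$ with $0<\eta<\varepsilon$. Let $B$ be the model on the complete graph $K_r$ with the following distribution: choose a uniformly random bijection $[r]\to[r]$, and change each letter to $0$ independently with probability $\eta$. Its support is $\Omega(K_r)$. All its $t$-vertex submodels are isomorphic to one model $A$.

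Choose $C\to(B)^A_{c+2^t}$, with graph $G$ and distribution $\nu$. At every vertex of $C$, each non-zero letter has probability $(1-\eta)/r$. Let $\sigma_1,\dots,\sigma_L$ be a list in which each $x\in\Omega(G)$ occurs $L\nu(x)$ times. Note that $L$ depends only on $r,t,c$ and $\varepsilon$.

For each $j\le r$, group the parts of $\cal P$ of size $j$ into batches of $L$ parts, leaving out fewer than $L$. At most $r^2L$ points are left out in total. For each vertex $v$ of $C$, build a set $X_v\subseteq[n]$ as follows. If $\{p_1,\dots,p_j\}$ is the $i$th part of a batch and $1\le\sigma_i(v)\le j$, put $p_{\sigma_i(v)}$ into $X_v$. Each $X_v$ is admissible, adjacent vertices get disjoint sets, and
$$|X_v|\ge\frac{1-\eta}{r}\,(n-r^2L).$$
For large $n$ we can therefore shrink every $X_v$ to size $k=\lfloor(1-\varepsilon)n/r\rfloor+1$.

Call $v$ \emph{occupied} if $X_v$ contains a member of $\cal F$, and in that case fix such a member $F_v$. It is admissible. The sets $X_v$ on a copy of $B$ are disjoint, have equal sizes, and leave $n-rk<\ecd^r({\cal F})$ points uncovered. So every copy of $B$ has an occupied vertex.

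Color a copy $v_1<\dots<v_t$ of $A$ by the color of $(F_{v_1},\dots,F_{v_t})$ if all its vertices are occupied. Otherwise color it by the set $\{i:v_i\text{ is occupied}\}$, regarded as a new color. Let $v_1<\dots<v_r$ be a monochromatic copy of $B$. Since $t<r$, for each $i<r$ it has two $t$-subsets that differ only by the exchange of $v_i$ and $v_{i+1}$. Hence $v_i$ is occupied if and only if $v_{i+1}$ is. So all $r$ vertices are occupied, and $F_{v_1},\dots,F_{v_r}$ are the required sets.
\end{proof}

\section{A generalization of a theorem of Matou\v{s}ek and R\"odl}

Here the graphs have no edges, so a model is an ordered set with a positive rational distribution on $\Sigma^V$. We have to represent $B$ by such a distribution in such a way that all copies of $A$ get the same marginal.

\begin{proof}[Proof of Theorem \ref{euclid}]
We may assume that $B$ contains a copy of $A$. Let $R$ be larger than the circumradius of $B$. Then $B$ lies on a sphere of radius $R$ whose center is outside its affine hull. The position vectors from this center are linearly independent, so the matrix
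$$\rho_{uv}=1-\frac{\|u-v\|^2}{2R^2},\qquad u,v\in B,$$
is positive definite.

Let $g$ be a standard Gaussian variable and let $\eta>0$ be small. Choose an odd step function $h$ with finitely many steps such that $\mathbb E\,h(g)^2=1$ and $\|h(g)-g\|_2\le\eta$. Let $\Sigma_0\subset\mathbb R$ be the set of values it takes with positive probability. For standard jointly Gaussian $g,g'$ with correlation $\rho$, put $f(\rho)=\mathbb E\,h(g)h(g')$. Then $f$ is continuous on $[-1,1]$, $f(\pm1)=\pm1$, and $|f(\rho)-\rho|\le2\eta$ by the Cauchy--Schwarz inequality.

Choose $\rho^*_{uv}$ with $f(\rho^*_{uv})=\rho_{uv}$, making the same choice for equal entries and taking $\rho^*_{vv}=1$. Then $|\rho^*_{uv}-\rho_{uv}|\le2\eta$, so for small $\eta$ the matrix $(\rho^*_{uv})$ is positive definite. Let $(g_v)_{v\in B}$ be a centered Gaussian vector with this covariance, and let $\nu_0$ be the law of $x=(h(g_v))_{v\in B}$. This distribution is positive on $\Sigma_0^B$ and has the same marginal on all copies of $A$. It also satisfies
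\begin{equation}\label{dist}
R^2\,\mathbb E_{\nu_0}x_v^2=R^2,\qquad R^2\,\mathbb E_{\nu_0}(x_u-x_v)^2=\|u-v\|^2 .
\end{equation}

The signed measures on $\Sigma_0^B$ with total mass $1$ and equal marginals on all copies of $A$ form an affine space defined over $\mathbb Q$. Its rational points are dense in it. So we can write $\nu_0=a_1\nu_1+\dots+a_l\nu_l$, where the $a_i$ are positive with sum $1$ and each $\nu_i$ is a positive rational distribution in this space.

Take the alphabet $\Sigma=\Sigma_0^l$, with any one of its letters in the role of $0$. Let $\widehat B$ be the edgeless model on $B$ with distribution $\nu_1\otimes\dots\otimes\nu_l$. All copies of $A$ in $B$ carry isomorphic submodels, which we denote by $\widehat A$. By Theorem \ref{main}, choose $\widehat C\to(\widehat B)^{\widehat A}_c$, with distribution $\nu$. We may take $\widehat C$ edgeless, because the graph $G$ constructed in Lemma \ref{reduction} has no edges when $B$ has none.

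For $v\in\widehat C$, let $x_v^1,\dots,x_v^l$ be the components of the letter at $v$, viewed as real random variables. Put
$$p_v=R\,\bigl(\sqrt{a_1}\,x_v^1,\dots,\sqrt{a_l}\,x_v^l\bigr)\in L^2(\nu)^l .$$
Since $\nu$ is positive everywhere and $|\Sigma_0|\ge2$, the functions $x_v^1$ are linearly independent. So $C=\{p_v\}$, with the order of $\widehat C$, is an ordered simplex.

The norm of $p_v$ and the distance $\|p_u-p_v\|$ depend only on the marginals of $\nu$ on $\{v\}$ and $\{u,v\}$. By (\ref{dist}), every $p_v$ has norm $R$, every copy of $\widehat B$ gives a copy of $B$, and every copy of $\widehat A$ gives a copy of $A$. Thus a coloring of the copies of $A$ in $C$ colors the copies of $\widehat A$ in $\widehat C$. Take a monochromatic copy of $\widehat B$. All copies of $A$ inside it are copies of $\widehat A$, so they have the same color.
\end{proof}

\begin{remark}
Suppose that the distances in $B$ belong to a dense set $S\subseteq(0,\infty)$. Being the distance matrix of a simplex is an open condition. So the distances in $C$ between points that lie in no common copy of $B$ can be moved slightly into $S$, and $C\to(B)^A_c$ still holds. Hence the ordered simplices with distances in $S$ form a Ramsey class as well.
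\end{remark}

\section{Examples}\label{examples}

We begin with the family of all $k$-subsets of $[n]$. For $n\ge rk$ its equitable $r$-colorability defect is $n-r(k-1)$.

\begin{theorem}
For fixed $r\ge3$ and $c\ge1$, one has $n_c(r,k)=(r+o(1))k$ as $k\to\infty$.
\end{theorem}

\begin{proof}
If $n<rk$, then $\KG(n,k)$ contains no $K_r$. If $n\ge(r+\varepsilon)k$, then the defect is at least $\varepsilon n/(r+\varepsilon)$. For large $k$, Theorem \ref{kneser} applies with $t=2$ and the partition into singletons.
\end{proof}

\begin{remark}
The bound $r$ on the parts in Theorem \ref{kneser} cannot be raised. If all parts have size $r+1$ and $k=n/(r+1)+1$, then for large $n$ the $k$-sets have defect $n/(r+1)$, but none of them is admissible.
\end{remark}

\begin{remark}
With $t=r-1$, Theorem \ref{kneser} gives the conclusion of the Kneser-shift theorem for every $r$, provided that $n\ge(r+\varepsilon)k$ and $k$ is large. It does not answer the question in \cite{P} of whether a bounded excess $n-rk$ suffices for composite $r$.
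\end{remark}

The next example concerns the fractional chromatic number $\chi_f$. Taking $F=K_r$ and $\varepsilon<1$, it strengthens the theorem of Folkman \cite{F} and of Ne\v{s}et\v{r}il and R\"odl \cite{NR0} that $K_r$ has a Ramsey graph with no $K_{r+1}$.

\begin{theorem}
For every graph $F$, every $c\ge1$ and every $\varepsilon>0$ there is a graph $G$ with $\chi_f(G)\le\chi_f(F)+\varepsilon$ such that every $c$-coloring of the edges of $G$ has a monochromatic induced copy of $F$.
\end{theorem}

\begin{proof}
Assume that $F$ has an edge, and take $q=1$, so that $\Omega(F)$ is the family of independent sets. There is a rational distribution $\mu$ on $\Omega(F)$ that covers each vertex with probability exactly $1/\chi_f(F)$. For rational $\theta\in(0,1)$, Lemma \ref{fill} applies to $\mu^\theta$ with both graphs equal to $F$. With any order on the vertices, it gives a model $B$ on $F$ in which each vertex is covered with probability $\theta^2/\chi_f(F)$. All edges of $B$ are isomorphic to one model $A$. Let $G$ be the graph of a model $C\to(B)^A_c$. It has the required Ramsey property, and its distribution shows that $\chi_f(G)\le\chi_f(F)/\theta^2$. Take $\theta$ close to $1$.
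\end{proof}

Theorem \ref{AJ} needs only a bounded defect, while our proof of Theorem \ref{kneser} needs a linear one and gives no useful bound on $n_0$. We leave open whether a bounded defect suffices for $t\ge2$. The first case to decide is whether $n_2(3,k)=3k+O(1)$.

\end{document}
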